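# Vizing's Theorem in Deterministic Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that colors the edges of a simple graph with $n$ vertices, $m$ edges and maximum degree $\Delta$ using $\Delta+1$ colors in $O(m\log^2\Delta\,\log n)$ time. The best previous deterministic bound was $m\cdot 2^{O(\sqrt{\log\Delta})}\log n$, and near-linear time was known only with randomization. The algorithm uses long alternating paths to move uncolored edges into large stars, and so repeatedly shrinks a vertex cover of the uncolored edges.

## 1. Introduction

Vizing [14] proved that every simple graph has a proper edge coloring with $\Delta+1$ colors. The main known time bounds for finding one are as follows.

| Reference | Time | Type |
|---|---|---|
| Vizing [14] | $O(mn)$ | deterministic |
| Arjomandi [1]; Gabow et al. [11]; Sinnamon [13] | $\tilde O(m\sqrt n)$, then $O(m\sqrt n)$ | deterministic |
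| Bhattacharya, Carmon, Costa, Solomon, Zhang [5] | $\tilde O(mn^{1/3})$ | randomized |
| Assadi [2] | $\tilde O(n^2)$ | randomized |
| Bhattacharya, Costa, Solomon, Zhang [6] | $\tilde O(mn^{1/4})$ | randomized |
| Assadi, Behnezhad, Bhattacharya, Costa, Solomon, Zhang [3] | $O(m\log\Delta)$ | randomized |
| The same authors [4] | $m\,2^{O(\sqrt{\log\Delta})}\log n$ | deterministic |
| **This paper** | $O(m\log^2\Delta\,\log n)$ | **deterministic** |

Deterministic near-linear time has long been known for bipartite graphs [8]. We obtain it for all simple graphs.

**Theorem 1.** *There is a deterministic algorithm that computes a $(\Delta+1)$-edge coloring of any simple graph with $n$ vertices, $m$ edges and maximum degree $\Delta\ge2$ in $O(m\log^2\Delta\,\log n)$ time.*

This improves the main theorem of [5] by a polynomial factor and removes its randomness. It also replaces the factor $2^{O(\sqrt{\log\Delta})}$ in the best deterministic bound [4] by $O(\log^2\Delta)$. The randomized algorithm of [3] remains faster, by a factor $O(\log\Delta\log n)$.

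The bound is for the word RAM and uses a table of $O(n\Delta)$ words that need not be initialized. With balanced search trees in place of the table, the space is $O(m)$ and the time is $O(m\log^3\Delta\log n)$.

As one application, Chuzhoy, Khanna and Song [7] remark that the update time of their dynamic maximal matching algorithm drops from $n^{1/2+o(1)}$ to $\tilde O(\sqrt n)$ if it uses the randomized algorithm of [3]. Theorem 1 is a deterministic replacement for that subroutine.

A *cover* of a partial coloring is a vertex set that meets every uncolored edge. Its *volume* is $\operatorname{vol}(X)=\sum_{x\in X}\deg(x)$. Our main technical result is the following.

**Theorem 2 (halving).** *Let $G$ be a simple graph with $m$ edges and maximum degree less than $q$. Given a proper partial $q$-edge-coloring with a cover of volume $W$, one can deterministically compute a proper partial $q$-edge-coloring with a cover of volume at most $W/2$ in time $O(m\log^2q+qW\log q)$.*

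### The idea

Suppose that $G$ is regular and that $k$ uncolored edges form stars with $d$ edges each. Vizing's procedure colors an edge by flipping an alternating path, one of whose two colors may be any color missing at the star's center. Each center misses at least $d$ colors. With this freedom we aim to select about $kd/\Delta$ edges whose color pairs are pairwise equal or disjoint. Their paths are then essentially edge-disjoint.

Follow each path for $Am/k$ steps, where $A$ is a parameter. If many paths end, we color many edges cheaply. Otherwise an average vertex lies on about $Ad$ of the paths. Moving the corresponding uncolored edges along their paths to such a vertex creates a star about $A$ times larger than the old ones. Both outcomes are progress, so we never need random sampling to find a short path.

Section 3 carries this out. The obstacle is that many edges of one star may ask for the same second color, and Section 4 removes it. Sections 5 and 6 prove Theorems 2 and 1.

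### Ideas taken from earlier work

The usefulness of a small cover of the uncolored edges is the insight of [5]. Our pairs and forks are the u-fans of [11]. Reserving missing colors and turning colliding fans into u-fans follow [3]. Moving an uncolored edge along its Vizing chain appears in [9, 3], among others.

Disjoint color pairs, and flips that spread out missing colors, are used in the parallel algorithms of [10, 12]. The recursion in Section 6 combines Euler partitions [1, 11] with deleting edges at a small dominating set, as in [12]. The new ingredient is the use of long paths to shrink the cover.

## 2. Preliminaries

Logarithms have base 2. The graph $G$ is simple, has $m$ edges and has no isolated vertices. The palette is $\mathbb Z_q=\{0,\dots,q-1\}$ with $q>\Delta(G)$. A *coloring* is a proper partial edge coloring.

A *slot* $(v,c)$ consists of a vertex and a color. It is *free* if $v$ misses $c$, meaning that no edge at $v$ has color $c$. An operation *fills* a slot if the slot is free before the operation and not after it.

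**Flips.** For colors $a\ne b$, consider the spanning subgraph formed by the edges of these two colors. Its components are cycles and paths, where a single vertex counts as a path. A path component has exactly two free slots with colors in $\{a,b\}$, and they lie at its ends. In particular, a vertex missing $a$ or $b$ is an end of its component. *Flipping* a component exchanges $a$ and $b$ on it.

**Slides.** Suppose $xv$ is uncolored, $v$ misses $c$, and $xw$ has color $c$. A *slide* uncolors $xw$ and gives $xv$ the color $c$. It fills $(v,c)$ and frees $(w,c)$. Flips and slides keep the coloring proper.

**Particles.** In Sections 3–5 there is a fixed vertex set $X$ and a growing vertex set $Y$. Some uncolored edges are designated as *particles*. Each particle has a *root*, which is an endpoint in $X$ and is written first. A slide moves a particle to a new edge.

A particle is *retired* when it is colored or *delivered*. To deliver it, we move it to an edge at some vertex $z$, add $z$ to $Y$, and stop regarding it as a particle. Uncolored edges that are not particles are never touched.

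**Fans.** A *fan* with root $x$ is a sequence $(v_0,c_0),\dots,(v_r,c_r)$ such that:

- the *leaves* $v_i$ are distinct neighbors of $x$, and $xv_0$ is a particle rooted at $x$;
- every slot $(v_i,c_i)$ is free;
- $xv_{i+1}$ has color $c_i$ for $i<r$.

The fan is *closed* if $c_r=c_j$ for some $j<r$. *Rotating it to $v_i$* means performing the slides with colors $c_0,\dots,c_{i-1}$. This moves the particle to $xv_i$. It changes only edges of the fan and fills only the slots $(v_h,c_h)$ with $h<i$.

**Tracks.** A *track* of length $\ell$ with distinct colors $\alpha,\beta$ consists of a particle $xv_0$ and a path $v_0v_1\cdots v_\ell$ avoiding $x$. Here $x$ misses $\alpha$, $v_0$ misses $\beta$, and the path is colored $\alpha,\beta,\alpha,\dots$. The track *visits* $v_1,\dots,v_\ell$.

We can *advance* the track to any edge $v_{i-1}v_i$ by $i$ slides. The first two slides use the free slots $(x,\alpha)$ and $(v_0,\beta)$. Each later slide uses the slot freed two slides earlier. Afterwards the particle lies on $v_{i-1}v_i$, and $v_i$ misses the former color of that edge. Advancing changes only edges of the track and fills no slots other than $(x,\alpha)$ and $(v_0,\beta)$. Until it is advanced, a track is only a record.

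**Pairs and forks.** A *pair* of color $c$ consists of two particles $xv,xw$ with the same root, where $v$ and $w$ miss $c$. A *fork* of color $c$ consists of two particles $xv,x'v$ with distinct roots $x,x'$, where $v$ misses $c$.

**Reservations.** A pair *reserves* $(v,c)$ and $(w,c)$, a fork reserves $(v,c)$, and a track reserves $(x,\alpha)$ and $(v_0,\beta)$. We maintain the following invariant for the pairs, forks and tracks that we store.

> **(R)** Reserved slots are free. No slot is reserved twice, no particle belongs to two of these objects, and tracks are edge-disjoint.

*Dissolving* an object releases its reservations and leaves its particles where they are. A slot is *available* if it is free and unreserved.

Each reserved slot at $v$ can be charged to a different uncolored edge at $v$. Thus each edge at $v$ accounts for at most one unavailable slot at $v$. In particular, $v$ always has an available slot with a color in $\{0,\dots,\deg(v)\}$.

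A family of pairs is *disjoint* if it satisfies (R). It is *spread* if, in addition, pairs with the same root have different colors.

## 3. Coloring or gathering

**Lemma 3.** *Let $\operatorname{vol}(X)\le W$ and $A\ge1$. Suppose we are given $k\ge1$ items, which are either*

- *(I) $k$ particles, or*
- *(II) a spread family of $k$ pairs.*

*In $O(Am+qW)$ deterministic time we can modify the coloring so that all remaining particles have roots in $X$, the volume of $Y$ grows by at most $W/A$, and the following holds.*

- *In case (I), either at least $k/128$ particles are retired, or we obtain a disjoint family of at least $k/64$ pairs.*
- *In case (II), at least $k/32$ particles are retired.*

The rest of this section proves the lemma.

### 3.1 Setup

Note that $k\le W$ and $k\le m$. Put
$$p=\frac{k}{2W},\qquad \theta=\frac{W}{Ak},\qquad g=\frac{k^2}{4096\,W},\qquad \ell=\Big\lceil\frac{2m}{\theta g}\Big\rceil=O\Big(\frac{Am}{k}\Big).$$
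The number $g$ may be smaller than 1. All tracks have length $\ell$, and initially there are none.

All items start out *active*, and a deactivated item never becomes active again. Let $d_x$ be the number of active items with root $x$.

The algorithm makes progress through *events*. An event colors a particle, creates a pair, or creates a track. In case (I), a particle is deactivated when it is colored or joins a pair or track. In case (II), a pair is deactivated when it is dissolved.

The algorithm works in rounds. Before the first round and after every round, it performs a **cleanup**:

1. While some vertex $z$ is visited by at least $\deg(z)/\theta$ tracks, advance each of them to an edge at $z$. Dissolve these tracks and deliver their particles to $z$.
2. For every $x$ with $0<d_x<p\deg(x)$, deactivate all items with root $x$.

By (R), advancing a track harms no other track or pair. After a cleanup,
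$$\#\text{tracks}\ \le\ \frac1\ell\sum_z\frac{\deg(z)}{\theta}\ \le\ g. \tag{1}$$
A new round starts if at least $k/4$ items are active. Otherwise the algorithm stops. A round consists of the three steps in Sections 3.2–3.4.

### 3.2 Choosing the first color

Let $t_c$ be the current number of tracks using color $c$. By (1), $\sum_c t_c\le2g$. Let
$$N_c=\sum_{x:\ (x,c)\text{ available}}d_x .$$

Between rounds, the active items with root $x$ reserve nothing at $x$. So if $d_x>0$, the number of available slots at $x$ is at least
$$q-\deg(x)+d_x\ \ge\ \frac{q\,d_x}{\deg(x)}\ \ge\ pq.$$
Hence $\sum_cN_c\ge pqk/4=512\,qg$.

Choose $\alpha$ maximizing $N_\alpha-128\,q\,t_\alpha$, and write $N=N_\alpha$. Averaging over the $q$ colors gives
$$N\ \ge\ 128\,q\,t_\alpha+256\,g\ >\ 0. \tag{2}$$
Let $S$ be the set of vertices $x$ with $d_x>0$ and $(x,\alpha)$ available. Then $\operatorname{vol}(S)\le N/p$. Dissolve all tracks that use $\alpha$.

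### 3.3 The scan

A *gadget* of color $\beta\ne\alpha$ is one of the following objects. It is made of active items with roots in $S$, and it has three free *key slots*.

| Gadget | Key slots |
|---|---|
| closed fan with root $x$ and $c_j=c_r=\beta$, $j<r$ | $(x,\alpha),\ (v_j,\beta),\ (v_r,\beta)$ |
| fork $xv,x'v$ of color $\beta$ | $(x,\alpha),\ (x',\alpha),\ (v,\beta)$ |
| pair $xv,xw$ of color $\beta$ | $(x,\alpha),\ (v,\beta),\ (w,\beta)$ |

The first two kinds occur in case (I), and the third in case (II). *Discarding* a gadget leaves its items active. A discarded fork is dissolved, whereas a discarded pair is kept as a pair, with its reservations.

**Claim 4.** *While preserving (R), we can perform some number $e_0$ of events and find at least $(N-4qe_0)/2$ gadgets with these properties.*

- **(G1)** *Different gadgets use different items. For every root $x$ of a gadget, $(x,\alpha)$ is available. Gadgets with a common root have different colors.*
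- **(G2)** *The closed fans have disjoint leaf sets. None of their leaves misses $\alpha$, all their slots $(v_i,c_i)$ are available, and none of their edges lies on a track.*

*No track is created. Each event deactivates one or two items and dissolves at most one pair or track. Only coloring events dissolve pairs.*

*Proof in case (II).* Consider each $x\in S$. If $x$ has an active pair of color $\alpha$, dissolve it and color one of its edges $\alpha$. This is an event. It fills only the available slot $(x,\alpha)$ and a slot reserved by that pair. If $x$ has no such pair, declare all its active pairs to be gadgets.

Each event excludes fewer than $q$ pairs, and (G1) holds because the family is spread.

*Proof in case (I).* We keep a collection of stored gadgets. Each $x\in S$ takes one *turn*, unless it no longer misses $\alpha$. During its turn we go through its active particles one at a time and grow a fan $F$ from each.

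When $F$ reaches a leaf $v$, choose the color $c$ for that leaf as follows.

- If $v$ misses $\alpha$, take $c=\alpha$.
- Otherwise, if $v$ is a leaf of a stored closed fan, take the color that this fan assigns to $v$.
- Otherwise, take any $c$ with $(v,c)$ available.

Then apply the first rule that fits.

1. **$x$ misses $c$.** Rotate $F$ to $v$ and color $xv$ with $c$. Dissolve any pair or track whose reserved slot is filled.
2. **The edge $xy$ of color $c$ lies on a track.** Advance the track to $xy$, dissolve it, and make $x$ the root of its particle. Rotate $F$ to $v$. One of $x,y$ now misses $c$. If $x$ does, color $xv$ with $c$. Otherwise create the pair $xv,xy$ of color $c$.
3. **An earlier fan of this turn contains an entry $(w,c)$.** Rotate that fan to $w$ and $F$ to $v$. Create the pair $xv,xw$ of color $c$.
4. **$v$ is a leaf of a stored closed fan $F'$, with root $x'$.** Rotate $F'$ to $v$. Replace $F'$ by the fork $xv,x'v$ of color $c$, and reserve $(v,c)$. Postpone the rotation of $F$ to $v$ until the end of the turn, and go to the next particle.
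5. **$c$ occurs earlier in $F$.** Store $F$ as a closed fan and go to the next particle.
6. **Otherwise,** the other end of the edge of color $c$ at $x$ is the next leaf of $F$.

Rules 1–3 are events, and an event ends the turn. When an event occurs, we first cancel the postponed rotations and discard:

- all gadgets that have $x$ as a root;
- the stored closed fan having $v$ as a leaf, if there is one;
- if $c=\alpha$, all gadgets that have $v$ as a root.

We now verify the claim, by induction over the execution.

*Roots and leaves are separate.* No edge of color $\alpha$ is changed during the scan. Indeed, fan edges are incident with a vertex missing $\alpha$, and no track uses $\alpha$. A leaf missing $\alpha$ triggers rule 1 at once. So the leaves of stored fans and the common vertices of forks never miss $\alpha$, while the roots of stored gadgets and the current root $x$ do. Consequently the rotations of $F'$ in rule 4 change no edge at $x$, provided $x'\ne x$.

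*Fans of one turn are disjoint.* By rules 3 and 5, rule 6 is applied at most once for each color in a turn. Distinct particles at $x$ have distinct other ends, since $G$ is simple. As long as the edges at $x$ are unchanged, no leaf is therefore reached twice in the turn. This gives $x'\ne x$ in rule 4, so the edges at $x$ do stay unchanged until the turn ends. Thus a turn reaches at most $\deg(x)$ leaves. By rule 3, its completed fans have disjoint color sets.

*Operations do not interfere.* Since rules 2 and 4 did not apply at earlier leaves, $F$ has no edge on a track, and only its last leaf can belong to a stored closed fan. Its slots $(v_i,c_i)$ with $c_i\ne\alpha$ are available. Hence a fan stored by rule 5 satisfies (G2).

A rotation changes only the edges of its own fan. It fills only available slots at leaves before the target leaf, and those leaves belong to no other stored or postponed fan. Advancing a track changes only its own edges and fills only its own reserved slots. So these operations harm no other object.

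The slots reserved in rules 2–4 are unreserved at that moment. Any other stored fan that relies on one of them is discarded or replaced. Thus (R) and (G2) persist.

In rule 1, coloring $xv$ fills $(x,c)$ and $(v,c)$. If $c=\alpha$ the first slot is available, and otherwise the second is. So at most one of them is reserved. That slot lies at a vertex missing $\alpha$, so it is not reserved by a fork. In rule 2, coloring $xv$ fills an available slot and a slot that was just freed. Hence each event dissolves at most one pair or track, and only rule 1 dissolves pairs.

*Property (G1).* The color of a gadget with root $x$ occurs in the fan grown from its particle at $x$. These fans have disjoint color sets, so the gadget colors are distinct. The scan reserves no slot of color $\alpha$. When it fills such a slot, it discards all gadgets rooted at that vertex.

*Counting.* Consider a particle counted by $N$ that is in no gadget at the end. For some event, it is rooted at $x$ or $v$, or it shared a fork with such a particle, or it belonged to the one additional discarded fan. This accounts for at most $4\Delta+1\le4q$ particles per event. Each gadget contains at most two particles, which gives the stated count. ∎

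### 3.4 Choosing the second color and using the gadgets

If $e_0\ge N/(8q)$, discard all gadgets and end the round.

Otherwise there are at least $N/4$ gadgets. Let $n_c$ be the number of gadgets of color $c$, and choose $\beta$ maximizing $n_\beta-8t_\beta$. Averaging and (2) give
$$n_\beta-8t_\beta\ \ge\ \frac{N/4-16g}{q}\ \ge\ \frac{N}{8q}. \tag{3}$$
In particular $n_\beta>0$, so $\beta\ne\alpha$. Dissolve all tracks using $\beta$, and discard all gadgets of other colors. By (G1), (G2) and (R), the remaining gadgets have pairwise disjoint sets of key slots.

We use these gadgets one at a time. If the gadget is a closed fan, rotate it to $v_j$ and put $v=v_j$. If it is a pair or fork, dissolve it. In every case we now have a particle $xv$, where $x$ misses $\alpha$ and $v$ misses $\beta$.

The $\alpha\beta$-component $P$ containing $v$ is a path with $v$ as one end. Let $z$ be its other end, with $z=v$ if $P$ is a single vertex. Follow $P$ from $v$ for at most $2\ell+1$ edges.

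**Long case: $P$ has more than $2\ell$ edges.** Create a track from $xv$ and the first $\ell$ edges of $P$. This is a valid track, because $x$ misses $\alpha$ and so is not an inner vertex of $P$.

**Short case: $P$ has at most $2\ell$ edges.** If the gadget is a fork and $z=x$, exchange the roles of $x$ and $x'$. Flip $P$, after which $v$ misses $\alpha$.

- If $z\ne x$, then $x\notin P$, so $x$ still misses $\alpha$. Color $xv$ with $\alpha$.
- If $z=x$ and the gadget is a pair $xv,xw$, then $x$ now misses $\beta$. The vertex $w$ missed $\beta$ and is not an end of $P$, so $w\notin P$. Color $xw$ with $\beta$.
- If $z=x$ and the gadget is a closed fan, then $x$ now misses $\beta$, and $xv_{j+1}$ now has color $\alpha$. As in the previous case, $v_r\notin P$. The colors $c_{j+1},\dots,c_{r-1}$ differ from $\alpha$ and $\beta$. Hence $(v_j,\alpha),(v_{j+1},c_{j+1}),\dots,(v_r,\beta)$ is a fan. Rotate it to $v_r$ and color $xv_r$ with $\beta$.

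So each gadget that is used yields one event. We check its effect on the other objects.

Changes in colors other than $\alpha,\beta$ involve only the edges and slots of the current fan. By (G2) they harm nothing. For the colors $\alpha,\beta$ we use two observations.

(a) *A track with an edge on $P$ has its path starting at $z$, and it reserves $(z,\beta)$.* Such a track was created in this step, since all older tracks using $\alpha$ or $\beta$ were dissolved. Its path is therefore a subpath of $P$ that starts at a vertex missing $\beta$, which must be an end of $P$. That end is not $v$, because different gadgets have different key slots.

(b) *Another closed fan with an edge on $P$ has $(z,\alpha)$ as a key slot.* Its root lies on $P$ and misses $\alpha$, so it is an end of $P$. It is not $v$, because $v$ has an edge of color $\alpha$ whenever $P$ has edges.

In the long case, (a) and $|P|>2\ell$ show that the new track is edge-disjoint from all other tracks. Its reservations are key slots of its own gadget, and nothing else reserves them. So (R) holds.

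In the short case, at most one slot of color $\alpha$ or $\beta$ is filled besides the gadget's own key slots, namely a slot at $z$. Dissolve the pair or track that reserves this slot, if there is one. Discard the gadget that has it as a key slot, if there is one. By (a) and (b), every other object remains valid.

Each event thus discards at most one other gadget, so this step has at least $n_\beta/2$ events. Each event deactivates one or two items. Apart from its own gadget, a coloring event dissolves at most one pair or track, and a track creation dissolves none. This ends the round.

### 3.5 Progress

Suppose a round has $e$ events. Let $t$ be the number of tracks dissolved when $\alpha$ and $\beta$ were chosen. We claim that
$$e\ \ge\ \frac{N}{16q}\qquad\text{and}\qquad t\ \le\ \frac e4. \tag{4}$$
If the round ends after the scan, then $e\ge N/(8q)$, while $t=t_\alpha\le N/(128q)$ by (2). Otherwise (3) and (2) give
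$$e\ \ge\ \frac{n_\beta}2\ \ge\ 4t_\beta+\frac N{16q}\ \ge\ 4(t_\beta+t_\alpha).$$
This proves (4). In particular every round has an event, so the algorithm terminates.

Over the whole run, let $C$, $Q$ and $T$ count the events that color a particle, create a pair and create a track, respectively. Put $E=C+Q+T$, and let $D$ be the number of delivered particles.

Cleanups deactivate at most $pW=k/2$ items in total, and fewer than $k/4$ items are active at the end. Each event deactivates one or two items. Hence
$$k/8\ \le\ E\ \le\ k.$$

Each track is dissolved when a color is chosen, or is dissolved by a coloring or pair event, or is delivered, or survives to the end. By (4) and (1),
$$T\ \le\ E/4+(C+Q)+D+g.$$
Since $g\le k/4096\le E/4$, we obtain
$$2C+2Q+D\ \ge\ E/2\ \ge\ k/16.$$

In case (II) we have $Q=0$, so $C+D\ge k/32$.

In case (I), only coloring events dissolve pairs, so the number $Q^*$ of surviving pairs is at least $Q-C$. Therefore $4(C+D)+2Q^*\ge k/16$. It follows that $C+D\ge k/128$ or $Q^*\ge k/64$.

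A vertex $z$ is added to $Y$ only when at least $\deg(z)/\theta$ particles are delivered to it. So $\operatorname{vol}(Y)$ grows by at most $\theta D\le\theta k=W/A$. At the end we dissolve the surviving tracks. All remaining particles have roots in $X$.

### 3.6 Running time

A table indexed by slots records the edge occupying a slot, the object reserving it, and the gadget having it as a key slot. With standard lazy initialization it is set up in $O(m)$ time and accessed in $O(1)$ time. Only $O(\deg v)$ entries at a vertex $v$ are nonempty, which gives the search-tree variant mentioned in Section 1.

We also keep:

- for each vertex $v$, linked lists of its available colors in $\{0,\dots,\deg v\}$, its active items, the gadgets rooted at it, and the tracks visiting it;
- pointers from edges to tracks, and from leaves to stored closed fans;
- a time-stamped array of the colors seen in the current turn;
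- the counters $d_x$, $t_c$ and $N_c$.

A slide, a step along a path, or a step in growing a fan then takes $O(1)$ time. Rotating or discarding a fan is charged to its growth. Advancing or dissolving a track is charged $O(\ell)$ to its creation. After the first cleanup, a cleanup needs to inspect only the vertices on new tracks and the roots whose $d_x$ changed.

A change in the availability of a slot updates one counter $N_c$. A change of $d_x$ updates at most $q$ counters, and there are at most $k$ such changes. These updates and the initialization cost $O(m+qk)$ in total.

Consider a round with $e$ events. Choosing the colors takes $O(q)$ time. Listing $S$ by going through the roots with active items takes $O(k)$ time. This is $O(N/p)$, because $N\ge256g=pk/8$. Building the gadgets takes $O(\operatorname{vol}(S))=O(N/p)$ time, and paths cost $O(\ell)$ per event.

By (4), $N/p=O(e\,qW/k)$. So the round costs $O\big(e(\ell+qW/k)\big)$. Since $E\le k$, the total time is
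$$O(m+k\ell+qW)=O(Am+qW).$$
This proves Lemma 3. ∎

## 4. Spreading the pairs

**Lemma 5.** *Given a disjoint family of $h\ge1$ pairs, we can obtain a spread family of at least $h/64$ pairs in $O((m+qh)\log q)$ deterministic time. The coloring is changed only by flips, so no particle moves.*

*Proof.* Forget the pairing, and let $M=2h$. Each of the $M$ particles $xv$ *holds* a free slot $(v,c)$, and the held slots are distinct. The *class* $(x,c)$ is the set of these particles that have root $x$ and hold a slot of color $c$.

We maintain the invariant that every nonempty class has at least two members. It holds initially. Let $\nu$ be the number of nonempty classes. If $\nu\ge M/128$, we take one pair from each class and stop. Otherwise we perform the following iteration.

*Matching the colors.* For $s\in\mathbb Z_q$, call a nonempty class $(x,c)$ *crowded* if the class $(x,s-c)$ is nonempty. Each root has fewer than $q/2$ nonempty classes. So each class is crowded for fewer than half of the values of $s$. Choose $s$ such that the crowded classes contain at most $M/2$ particles in total. Enumerating pairs of classes with a common root finds such an $s$ in $O(qM)$ time.

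*Switches.* The map $c\mapsto s-c$ is an involution. For each two-element orbit $\{c,s-c\}$, call every path component in these two colors that contains a held slot of either color a *switch*. A switch contains at most two such slots. A particle whose held color is a fixed point gets a dummy switch of its own.

*Applying* a switch flips its path and replaces each of its held slots $(v,c)$ by $(v,s-c)$. Applying a dummy switch does nothing. Each particle belongs to exactly one switch. Any set of switches can be applied simultaneously, and the held slots remain free and distinct. The switches are edge-disjoint, so they can be found and applied in $O(m)$ time.

*Selecting switches.* Call a particle *moving* if its switch is selected, and *staying* otherwise. For a class $K$, let $b_K$ be its number of moving members minus its number of staying members.

The vector $b$ equals $\sum_i\sigma_iu_i$. Here $\sigma_i=\pm1$ indicates whether switch $i$ is selected, and $u_i$ counts the particles of switch $i$ by class. Each switch has at most two particles, so $\sum_i\|u_i\|_2^2\le2M$.

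Choose the signs in order, so that $\sigma_iu_i$ has nonpositive inner product with the sum of the earlier terms. Then $\|b\|_2^2\le2M$, and hence $\|b\|_1\le\sqrt{2M\nu}$.

Now make two corrections.

1. In each class, choose two members and deselect their switches.
2. While some class has exactly one moving member, deselect that member's switch.

Each class triggers the second correction at most once. So at most $3\nu$ switches are deselected, and each changes $\|b\|_1$ by at most 4. Since $\nu<M/128$, we now have
$$\|b\|_1\ \le\ \sqrt{2M\nu}+12\nu\ <\ M/4.$$

Apply the selected switches. Each old class splits into a staying part and a moving part, and neither part has size one. Each new class is a union of at most two such parts. So the invariant is preserved. Moreover, two nonempty parts are united only if both come from crowded classes.

*Number of iterations.* Let $H=\sum_K|K|\log|K|$, so that $0\le H\le M\log q$. The binary entropy of $y$ lies between $2\min(y,1-y)$ and 1. Hence, for $a,a'\ge0$ and with $0\log0=0$,
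$$2\min(a,a')\ \le\ (a+a')\log(a+a')-a\log a-a'\log a'\ \le\ a+a'.$$

Splitting the classes therefore lowers $H$ by at least $\sum_K(|K|-|b_K|)\ge3M/4$. Uniting parts raises $H$ by at most the total size of the crowded classes, which is at most $M/2$. So each iteration lowers $H$ by at least $M/4$.

There are thus at most $4\log q$ iterations, and each takes $O(m+qM)$ time. ∎

## 5. Proof of Theorem 2

Let $X$ be the given cover. If $W=0$ there is nothing to do, so assume $W\ge1$. Make every uncolored edge a particle, rooted at an endpoint in $X$. There are at most $W$ particles. Set
$$Y=\emptyset,\qquad J=2^{17}\lceil\log(4q)\rceil,\qquad A=8J.$$

Repeat the following step $J$ times, stopping early if no particle remains.

> Let $k$ be the current number of particles, and apply Lemma 3(I) to them. If fewer than $k/128$ are retired, we obtain a disjoint family of at least $k/64$ pairs. Lemma 5 turns it into a spread family of at least $k/2^{12}$ pairs. Apply Lemma 3(II) to that family, which retires at least $k/2^{17}$ particles. Finally, dissolve all pairs.

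Each step retires at least a $2^{-17}$ fraction of the particles and increases $\operatorname{vol}(Y)$ by at most $2W/A$. So at the end $\operatorname{vol}(Y)\le W/4$, and at most $W/(4q)$ particles remain. The roots of the remaining particles have total volume at most $W/4$.

Every uncolored edge is either a remaining particle or a delivered edge, and a delivered edge has an endpoint in $Y$. Hence $Y$ together with the remaining roots is a cover of volume at most $W/2$.

A step with $k$ particles takes time $O(m\log q+qW+qk\log q)$. The values of $k$ decrease geometrically, so they sum to $O(W)$. The total time is $O(m\log^2q+qW\log q)$. ∎

## 6. Proof of Theorem 1

Theorem 2 takes $O(m\log^2q)$ time whenever $W=O(m\log q/q)$. It remains to find an initial coloring with such a cover.

**Lemma 6.** *Let $q\ge10$ and $q>\Delta(G)$. In $O(m\log q)$ time we can find a set $X$ with $\operatorname{vol}(X)=O(m\log q/q)$ such that every vertex of degree greater than $q-4$ has at least three neighbors in $X$.*

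*Proof.* Start with $X=\emptyset$. Call a vertex *needy* if it has degree greater than $q-4$ and fewer than three neighbors in $X$.

Make passes $j=1,\dots,\lceil\log q\rceil$. In pass $j$, consider each $z\notin X$ in turn, and add it to $X$ if at least $\deg(z)/2^j$ of its neighbors are currently needy. Each pass takes $O(m)$ time.

Let $u_j$ be the number of needy vertices after pass $j$, with $u_0$ the initial number. At that time every $z\notin X$ has at most $\deg(z)/2^j$ needy neighbors. Every needy vertex has at least $q-5$ neighbors outside $X$. Therefore
$$(q-5)\,u_j\ \le\ 2m/2^j.$$
In the last pass $\deg(z)/2^j<1$. So afterwards no vertex outside $X$ has a needy neighbor, and no needy vertex remains.

In pass $j$, each needy vertex is counted for at most three added vertices. The volume added in this pass is therefore at most $3\cdot2^ju_{j-1}\le12m/(q-5)$. Summing over the passes proves the lemma. ∎

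We also use the standard Euler partition. In linear time, the edges of a graph can be split into two parts whose degrees differ by at most 2 at every vertex. To do this, join a new vertex to all vertices of odd degree. Then assign the edges alternately to the two parts along an Euler tour of each component, starting at the new vertex in its component.

**Lemma 7.** *If $q>\Delta(G)$, then in $O(m\log^3q)$ deterministic time we can compute a partial $q$-coloring with a cover of volume at most $m\log q/q$.*

*Proof.* We use recursion on $q$, ignoring isolated vertices and graphs without edges.

If $q<10$, start with the empty coloring and the cover $V(G)$, which has volume $2m$. A constant number of applications of Theorem 2 suffices.

Let $q\ge10$, and take $X$ from Lemma 6. For each vertex of degree greater than $q-4$, choose three edges joining it to $X$. Delete all chosen edges to obtain $G'$. Then:

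- $\Delta(G')\le q-4$;
- $X$ meets every deleted edge;
- every vertex outside $X$ loses at most three edges.

Split $G'$ into $G_1$ and $G_2$ by an Euler partition, and let $q'=\lfloor q/2\rfloor$. Degrees in $G_i$ are at most $(q-4)/2+1$, and so at most $q'-1$.

Recursively color $G_1$ and $G_2$ with disjoint palettes of $q'$ colors each, obtaining covers $X_1$ and $X_2$. Together these give a partial $q$-coloring of $G$ with cover $X\cup X_1\cup X_2$.

A vertex $v\in X_i\setminus X$ is not isolated in $G_i$. Therefore
$$\deg_G(v)\ \le\ \deg_{G'}(v)+3\ \le\ 2\deg_{G_i}(v)+5\ \le\ 7\deg_{G_i}(v).$$
So the volume of the cover in $G$ is at most
$$\operatorname{vol}(X)+7m\,\frac{\log q'}{q'}=O\Big(\frac{m\log q}{q}\Big),$$
with an absolute constant. A constant number of applications of Theorem 2 reduces it to at most $m\log q/q$, in $O(m\log^2q)$ time.

The recursion has depth $O(\log q)$, and the graphs at each depth are edge-disjoint. The total time is $O(m\log^3q)$. ∎

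**Proof of Theorem 1.** Apply Lemma 7 with $q=\Delta+1$. Then apply Theorem 2 repeatedly, each time in $O(m\log^2q)$ time. After $O(\log n)$ applications the cover has volume less than 1. It is then empty, so every edge is colored. Since $q\le n$, the total time is
$$O(m\log^3q+m\log^2q\,\log n)=O(m\log^2\Delta\,\log n).\qquad∎$$
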